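\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\z}{\mathbb{Z}}

\begin{document}
\title[A discrete Howe--Moore group]{A discrete group with the Howe--Moore property and no infinite Sidon set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lacunary sets show that the Riemann--Lebesgue lemma fails for measures on $\mathbb{T}$. We construct an infinite finitely generated group $G$ on whose dual it holds for all measures, up to an additive constant: the matrix coefficients of every unitary representation of $G$ without invariant vectors vanish at infinity. Thus an infinite discrete group can have the Howe--Moore property, all its ergodic actions can be mixing, and it can fail to contain an infinite Sidon set. The group is a limit of hyperbolic groups, and it satisfies an averaging inequality of Powers type in all these representations at once.
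\end{abstract}
\maketitle

\section{Introduction}

Sidon proved that, if $E=\{n_1<n_2<\cdots\}\subseteq\mathbb{N}$ and $\inf_k n_{k+1}/n_k>1$, then there is a constant $K$ such that
\begin{equation}\label{sidonT}
\sum_{n\in E}|a_n|\leq K\Big\|\sum_{n\in E}a_nz^n\Big\|_{L^\infty(\mathbb{T})}\quad\text{for all finitely supported }(a_n).
\end{equation}
By duality, every bounded function on $E$ is a sequence of Fourier coefficients of a measure. So the decay of Fourier coefficients, which holds on $L^1$ and is quantified on $L^p$ by the Hardy--Littlewood inequality, is lost for measures.

For a discrete group $G$, the role of the measures is played by $B(G)=C^*(G)^*$, the space of matrix coefficients of unitary representations. A set $E\subseteq G$ is a \emph{Sidon set} if
\begin{equation}\label{sidonG}
\sum_{g\in E}|a_g|\leq K\Big\|\sum_{g\in E}a_g\,g\Big\|_{C^*(G)}\quad\text{for all finitely supported }(a_g).
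\end{equation}
Infinite Sidon sets exist as soon as $G$ has an infinite abelian subgroup. The question whether they exist in every infinite group goes back to the 1970s; see Picardello \cite{Pi73} and De Michele and Soardi \cite{DS76}.

Wang \cite{Wa17} extended the notion to compact quantum groups. Youn \cite{Yo18} derived Hardy--Littlewood inequalities in that setting from growth and rapid decay, and showed along the way that $U_N^+$, $N\geq3$, has no infinite Sidon set. His argument compares rapid decay with the exponential growth of the dimensions of the irreducible corepresentations. It says nothing about $C_r^*(G)$, where these dimensions all equal one.

The strongest possible obstruction to lacunarity is the \emph{Howe--Moore property}: in every unitary representation without nonzero invariant vectors, all matrix coefficients vanish at infinity. Connected noncompact simple Lie groups with finite center have it \cite{HM79}. Whether an infinite \emph{discrete} group can have it is a question that goes back to Schmidt \cite{Sc84}; see also \cite{CCLTV}. To our knowledge both questions have remained open, and the purpose of this paper is to settle them.

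\begin{theorem}\label{main}
Every non-cyclic torsion-free hyperbolic group $G_0$, for instance $\FF_2$, has an infinite quotient $G$ with the following properties.
\begin{enumerate}
\item Put $\eta=10^{-6}$. For every nonempty finite set $A\subseteq G$ there is a finite set $F_A\subseteq G$ such that
\begin{equation}\label{powers}
\Big\|\frac1{|A|}\sum_{a\in A}\pi(aga^{-1})\Big\|\leq 10\,|A|^{-\eta}
\end{equation}
for all $g\in G\setminus F_A$ and all unitary representations $\pi$ of $G$ without nonzero invariant vectors.
\item $G$ has the Howe--Moore property. Equivalently, every function in $B(G)$ has a limit at infinity.
\item Every Sidon set in $G$ is finite.
\end{enumerate}
\end{theorem}

In \cite{Yo18} Sidon sets are defined by the norm of $C_r^*(G)$. That condition implies \eqref{sidonG}, so (3) holds for it as well.

For the regular representation of a free group, inequalities like \eqref{powers} come from ping-pong, as in the work of Powers \cite{Po75}. We force \eqref{powers} into all representations by adding relations, for one pair $(A,g)$ at a time. The general scheme, a limit of hyperbolic groups in which all proper subgroups become finite, is due to Gromov and Olshanskii \cite{Ol93}. Osin and Sonkin \cite{OS06} used it to obtain Kazhdan constants that are uniform over all generating sets.

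The difficulty here is that each $A$ must be treated together with all but finitely many $g$. The corresponding subgroups overlap, and the relations added for one of them can destroy the freeness of the others. We therefore keep track only of the norm in the regular representation, and prove two things about it. First, if this norm is small, then relations can be added which make it small in all representations without invariant vectors. For this we cover almost all of a large ball by a malnormal family of free subgroups (Section \ref{sec:cover}), and replace each of them by a group with a large spectral gap (Section \ref{sec:gap}). Second, the bound on the regular norm survives this operation for all the elements $g$ simultaneously (Section \ref{sec:stable}). Theorem \ref{main} is proved in Section \ref{sec:proof}, and Section \ref{sec:remarks} collects some by-products.

\section{Preliminaries}

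\subsection{Positive kernels}

For a finitely supported measure $\nu$ on $G$ we write $\pi(\nu)=\sum_g\nu(g)\pi(g)$ and $\check\nu(g)=\nu(g^{-1})$. The regular representation is $\lambda_G$, and $\lambda_{G/P}$ is the quasi-regular representation. If $\nu\geq0$ and $P'\leq P$, then
\begin{equation}\label{herz}
\|\lambda_{G/P'}(\nu)\|\leq\|\lambda_{G/P}(\nu)\|,
\end{equation}
with equality if $P$ is amenable. We view $\lambda_{G/P}(\nu)$ as the kernel on $P\backslash G$ in which $Px$ is joined to $Pxs$ with weight $\nu(s)$.

\begin{lemma}\label{cover}
Let $\kappa\geq0$ be a kernel on a countable set $Y$, and let $(U_j)$ be subsets of $Y$. Suppose that each point lies in at most $M$ of them, and that any $x,y$ with $\kappa(x,y)>0$ lie in a common one. Then $\|\kappa\|\leq M\sup_j\|\kappa|_{U_j\times U_j}\|$.
\end{lemma}
\begin{proof}
For $\xi,\zeta\geq0$ we have $\langle\kappa\xi,\zeta\rangle\leq\sum_j\langle\kappa1_{U_j}\xi,1_{U_j}\zeta\rangle$. Apply the Cauchy--Schwarz inequality.
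\end{proof}

\subsection{Hyperbolic groups}

All our spaces are locally finite metric graphs with $\delta$-thin triangles, $\delta\geq1$, and $(x|y)_o$ is the Gromov product. Two geodesic segments are \emph{$r$-close} if their endpoints can be matched, in either order, within distance $r$. An \emph{axis} of a loxodromic isometry is a geodesic joining its two fixed points at infinity. We use the following standard fact, in which $\delta_1$ is a fixed multiple of $\delta$.

\medskip
\noindent\textbf{(BG)} Consider a finite or bi-infinite concatenation of geodesics $[x_i,x_{i+1}]$ with $(x_{i-1}|x_{i+1})_{x_i}\leq K$. Suppose that all of them, except possibly the first and the last, have length at least $2K+10\delta_1$. Then the path is a quasi-geodesic, and each break point shortens the distance between its ends by at most $2K+\delta_1$. A geodesic with the same endpoints lies in its $\delta_1$-neighbourhood. In the bi-infinite case this geodesic is a concatenation of segments, and the $i$-th one is $\delta_1$-close to a subsegment of $[x_i,x_{i+1}]$ omitting at most $K+\delta_1$ at each end.
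\medskip

For a finite set $A\subseteq G$ and $g\in G$ put $x_a=aga^{-1}$ and
\[\nu_{A,g}=\frac1{|A|}\sum_{a\in A}\delta_{x_a},\qquad H_{A,g}=\langle x_a^{-1}x_b:a,b\in A\rangle,\qquad T_A=\{a^{-1}b:a\neq b\in A\}.\]

\begin{lemma}\label{pingpong}
Let $G$ act on a $\delta$-hyperbolic graph $Y$ with base point $o$. Suppose that
\begin{equation}\label{turn}
d(o,co)\leq K\quad\text{and}\quad(y|cy)_o\leq K\qquad\text{for all }c\in T_A,\ y\in Y.
\end{equation}
There is $R=R(K,\delta)$ such that the following holds whenever $d(o,go)\geq R$.
\begin{enumerate}
\item Every nontrivial element of $H_{A,g}$ is conjugate to a loxodromic element whose axis contains segments $2\delta_1$-close to $\sigma$ and to $c\sigma$, for some $c\in T_A$. Here $\sigma$ is $[o,go]$ with $R/3$ removed at each end.
\item If $H_{A,g}$ acts freely on $G/P$, for instance if $P=1$, then
\[\|\lambda_{G/P}(\nu_{A,g})\|\leq2|A|^{-1/2}.\]
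\end{enumerate}
\end{lemma}
\begin{proof}
A cyclically reduced word $x_{a_1}^{-1}x_{a_2}\cdots x_{a_{2k-1}}^{-1}x_{a_{2k}}$ is conjugate to $g^{-1}c_1gc_2\cdots g^{-1}c_{2k-1}gc_{2k}$ with $c_i\in T_A$. Extend the sequence $o$, $g^{-1}o$, $g^{-1}c_1go$, $g^{-1}c_1gc_2g^{-1}o,\dots$ periodically. Consecutive points are at distance at least $d(o,go)-K$, and the Gromov products are at most $2K$. So (BG) gives (1). It also shows that, for fixed $a$, the elements $x_a^{-1}x_b$ with $b\neq a$ are a free basis of $H_{A,g}$. The measure $\check\nu_{A,g}*\nu_{A,g}$ is supported on $H_{A,g}$. Hence (2) follows from the formula $\|\sum_a\lambda(x_a)\|=2\sqrt{|A|-1}$, $|A|\geq2$, of \cite{AO76}.
\end{proof}

Condition \eqref{turn} is local. Indeed, if $(y|cy)_o\geq K\geq d(o,co)$, then by thinness of triangles $c$ moves the point of $[o,y]$ at distance $K$ from $o$ by at most $d(o,co)+3\delta$. So, when $d(o,co)\leq K$, condition \eqref{turn} holds for $c$ provided that
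\begin{equation}\label{local}
d(z,cz)>d(o,co)+3\delta\quad\text{for all $z$ with }d(o,z)=K.
\end{equation}

\begin{definition}
A group is \emph{admissible} if it is hyperbolic and non-abelian, its finite subgroups are cyclic of odd order, and its nontrivial elements of finite order have finite centralizers.
\end{definition}

An infinite virtually cyclic subgroup of an admissible group has no nontrivial finite normal subgroup and no involution, so it is cyclic. Hence two non-commuting elements generate a non-elementary subgroup, which contains free groups of every finite rank. Also, every element of infinite order lies in a malnormal quasiconvex infinite cyclic subgroup.

Let $c\neq1$ have finite order in an admissible group. For each $r$, only finitely many $x$ satisfy $|x^{-1}cx|\leq r$. So in any Cayley graph the points that $c$ moves by at most $r$ form a bounded set, and \eqref{local} holds for large $K$.

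\subsection{Dehn filling}

A finite collection $\{P_i\}$ of subgroups is \emph{malnormal} if $P_i\cap xP_jx^{-1}\neq1$ implies $i=j$ and $x\in P_i$. Let $G$ be hyperbolic, and let $\{P_i\}$ be a malnormal collection of infinite quasiconvex subgroups. Then $G$ is hyperbolic relative to $\{P_i\}$ \cite[Theorem 7.11]{Bo12}.

The \emph{cusped space} $X$ of \cite{GM08} is a Cayley graph of $G$ with a combinatorial horoball attached along each coset $xP_i$. It is locally finite, and $G$ acts on it properly. The \emph{depth} of a point is its distance from the Cayley graph. The stabilizer of the horoball at $xP_i$ is $xP_ix^{-1}$, and a path can leave a horoball only through an element of its coset.

Given $N_i\trianglelefteq P_i$, the \emph{filling} $\bar G$ is the quotient of $G$ by the normal closure of $\bigcup_iN_i$. We denote images in $\bar G$ by a bar. The cusped space $\bar X$ of $(\bar G,\{\bar P_i\})$ is a quotient of $X$, so balls in $\bar X$ are images of balls in $X$. A statement holds for \emph{all long fillings} if it holds whenever the $N_i$ avoid a certain finite subset of $G\setminus\{1\}$.

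\begin{theorem}[\cite{Os07,GM08,AGM09}, and the appendix of \cite{Ag13}]\label{dehn}
There is $\delta$ such that $X$ is $\delta$-hyperbolic and, for every $R$ and every finite $E\subseteq G$, all long fillings have the following properties.
\begin{enumerate}
\item $\bar P_i\cong P_i/N_i$, and $\bar X$ is $\delta$-hyperbolic.
\item $X\to\bar X$ maps the ball of radius $R$ about $1$ isometrically onto the ball of radius $R$ about $1$.
\item If $e\in E$ and $\bar e\in\bar P_i$, then $e\in P_i$.
\end{enumerate}
\end{theorem}

It is essential for us that $\delta$ does not depend on the filling. If every $P_i/N_i$ is hyperbolic, then so is $\bar G$ \cite[Corollary 2.41]{Os06}.

\subsection{Graphical small cancellation}

Let $\Theta$ be a finite connected graph of girth $\tau$, whose edges are oriented and labelled by free generators of $\FF_n$. Suppose that non-backtracking paths read reduced words. The group of $\Theta$ is the quotient of $\FF_n$ by the words read on closed paths.

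\begin{theorem}[Gromov \cite{Gr03}; see \cite{Ol06}]\label{graphical}
If no word of length at least $\tau/6$ is read on two different non-backtracking paths, then the group of $\Theta$ is torsion-free and hyperbolic, and it has no nontrivial relation of length less than $\tau$.
\end{theorem}

\section{Quotients of free groups with a large spectral gap}\label{sec:gap}

The argument in this section is a quantitative form of the proof of property (T) for groups of randomly labelled expanders, due to Gromov \cite{Gr03} and Silberman \cite{Si03}. Let $x_1,\dots,x_n$ be a basis of $\FF_n$ and put $P=\langle x_ix_j^{-1}\rangle$, so that $\FF_n=P*\langle x_1\rangle$.

\begin{proposition}\label{gadget}
Let $p\equiv1\pmod4$ be a sufficiently large prime, $D=p+1$ and $n=D^{33}$. Every finite subset of $P\setminus\{1\}$ is avoided by some $N\trianglelefteq P$ with the following properties. The group $P/N$ is torsion-free and hyperbolic. If $\rho$ is a unitary representation of $\FF_n$ which is trivial on $N$ and has no nonzero $P$-invariant vector, then
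\[\Big\|\frac1n\sum_{i=1}^n\rho(x_i)\Big\|\leq\frac5{\sqrt D}.\]
\end{proposition}

\begin{proof}
By \cite{LPS88} there are connected bipartite $D$-regular graphs $\Theta$ of arbitrarily large girth $\tau$, with at most $D^\tau$ vertices, such that the eigenvalues of the simple random walk other than $\pm1$ have modulus at most $2/\sqrt D$. Orient the edges from left to right, and fix a proper edge colouring with $D$ colours. Split the generators into $D$ blocks of size $D^{32}$, one for each colour. Label each edge by a uniformly random generator from the block of its colour, independently. Non-backtracking paths then read reduced words.

Put $t=\lfloor\tau/7\rfloor$. Two different non-backtracking paths $(e_i)$ and $(e_i')$ of length $t$ can read the same word only if they start on the same side and have the same colours. In that case $e_i\neq e'_i$ for all $i$. The equations between the labels of $e_i$ and $e'_i$ involve at least $t$ edges and split them into classes of size at least two. So they hold with probability at most $D^{-16t}$. There are at most $D^{2\tau+t}\leq D^{15t+14}$ such pairs of paths. Hence Theorem \ref{graphical} applies with probability tending to one as $\tau\to\infty$.

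Start the simple random walk at a uniformly chosen left vertex. By Chebyshev's inequality, the following also holds with probability tending to one. In one step the walk reads each $x_i$ with probability at most $(1+1/D)/n$. In three steps it reads each word $x_ix_j^{-1}x_k$ with probability at least $(1+1/D)^{-1}n^{-3}$, provided that $x_j$ is not in the block of $x_i$ or of $x_k$.

Fix such a labelling with $\tau$ large. Let $N$ be the normal closure in $P$ of the words read on closed paths at a left vertex. The group of $\Theta$ is $(P/N)*\z$. So $P/N$ is torsion-free and hyperbolic, and $N$ avoids the given finite set.

Let $\xi,\zeta$ be unit vectors and $M=\frac1n\sum_i\rho(x_i)$. Put $\varepsilon_i=\|\xi-\rho(x_i)\zeta\|^2$ and
\begin{align*}
\mathcal E_1&=\frac1n\sum_i\varepsilon_i=2-2\operatorname{Re}\langle\xi,M\zeta\rangle,\\
\mathcal E_3&=\frac1{n^3}\sum_{i,j,k}\|\xi-\rho(x_ix_j^{-1}x_k)\zeta\|^2=2-2\operatorname{Re}\langle\xi,MM^*M\zeta\rangle.
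\end{align*}
For a vertex $v$, let $w_v$ be the word read on a path from a fixed left vertex to $v$. Define $f(v)=\rho(w_v)\xi$ if $v$ is on the left, and $f(v)=\rho(w_v)\zeta$ otherwise. This does not depend on the path. We have $1-s^3\leq(1+4/\sqrt D)(1-s)$ for every eigenvalue $s$ of the walk $(v_k)$. Therefore
\[\mathbb E\|f(v_0)-f(v_3)\|^2\leq(1+4/\sqrt D)\,\mathbb E\|f(v_0)-f(v_1)\|^2.\]
Each term of $\mathcal E_3$ is at most $3(\varepsilon_i+\varepsilon_j+\varepsilon_k)$. So the triples for which $x_j$ shares a block with $x_i$ or $x_k$ contribute at most $18\mathcal E_1/D$. For large $D$ we obtain
\[\mathcal E_3\leq\big((1+1/D)^2(1+4/\sqrt D)+18/D\big)\mathcal E_1\leq(1+5/\sqrt D)\,\mathcal E_1.\]

Let $\theta>0$ lie in the spectrum of $|M|$. Taking approximate singular vectors, we get $1-\theta^3\leq(1+5/\sqrt D)(1-\theta)$. Hence $\theta\leq5/\sqrt D$ or $\theta=1$. In the second case $1$ is an isolated point of the spectrum of $MM^*$, hence an eigenvalue. For an eigenvector $\xi$ the vectors $\rho(x_i)^*\xi$ all coincide, so $\xi$ is $P$-invariant. This was excluded.
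\end{proof}

\section{Covering balls by free subgroups}\label{sec:cover}

Let $G$ be admissible, with a finite generating set $S$. Fix $y_1,\dots,y_m\in G$ and put $q=3m$. Let $\Gamma$ be the Cayley graph in which the $y_i$ have length $1$ and the elements of $S$ have a large integer length $L$. The sum of $q^{-\mathrm{length}}$ over all words converges once $2m/q+2|S|q^{-L}<1$. So we can fix $L$ such that the balls $B_r=\{x\in G:|x|\leq r\}$ satisfy
\begin{equation}\label{growth}
|B_r|\leq O(1)\,q^r.
\end{equation}
In this section $\ell$ is a large parameter. The implied constants depend on $\Gamma$, and on $A$ where it appears, but not on $\ell$ or on the sets $W$ below. For each $w\in G$ fix a geodesic $\gamma_w$ from $1$ to $w$.

\subsection{Sparse sets}

\begin{definition}
A set $W\subseteq B_\ell\setminus B_{0.9\ell}$ is \emph{sparse} if the following holds for all $w,w'\in W$ and $h\in G$. If $\gamma_w$ and $h\gamma_{w'}$ have $100\delta_1$-close subsegments of length at least $\ell/100$, then $w=w'$ and $h=1$. We put $P_W=\langle w'w^{-1}:w,w'\in W\rangle$.
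\end{definition}

Let $W$ be sparse with $|W|\geq2$. Consider the graph with two vertices $v_0,v_1$ and one edge of length $|w|$ from $v_0$ to $v_1$ for each $w\in W$. Its fundamental group maps onto $P_W$. Its universal cover $\T_W$ maps equivariantly to $\Gamma$, by a map $f$ that sends the edges to the geodesics $x\gamma_w$, $x\in P_W$. A \emph{line} of $W$ is the image under $f$ of a bi-infinite reduced path.

By sparseness, adjacent edges meet with Gromov product less than $\ell/100$. So (BG) applies to reduced paths, and $f$ is a quasi-isometric embedding with $O(1)$-quasiconvex image. In particular $P_W$ is quasiconvex, and it is free on the elements $ww_0^{-1}$, $w\neq w_0$, for any fixed $w_0\in W$.

We say that a geodesic \emph{follows} a line if it has the same endpoints at infinity. It is then a concatenation of segments of length at least $0.85\ell$, each close to a part of one edge. An axis of a nontrivial element of $xP_Wx^{-1}$ follows the translate by $x$ of a line. We record the following consequence.

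\medskip
\noindent$(*)$ Let $\sigma$ follow a line of $W$, and let $\sigma'$ follow the translate by $x$ of a line of $W$. If $\sigma$ and $\sigma'$ have $10\delta_1$-close subsegments of length at least $0.04\ell$, then $x\in P_W$.
\medskip

Indeed, each of the two subsegments contains at most one break point. So they have corresponding parts of length greater than $0.013\ell$ which run along single edges $u\gamma_w$ and $xu'\gamma_{w'}$, with $u,u'\in P_W$. Sparseness gives $u=xu'$.

\begin{lemma}\label{sparse}
For large $\ell$, every sparse set $W$ with $|W|\geq2$ has the following properties.
\begin{enumerate}
\item $P_W$ is malnormal.
\item $\|\lambda_{G/P_W}(\nu)\|\leq2\|\lambda_G(\nu)\|$ for every $\nu\geq0$ supported in $B_{\ell/10}$.
\item Let $A$ be a fixed finite set such that $T_A$ consists of elements of finite order. If $|g|\geq\ell/20$, then $\|\lambda_{G/P_W}(\nu_{A,g})\|\leq2|A|^{-1/2}$.
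\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply $(*)$ to an axis of a nontrivial element of $P_W\cap xP_Wx^{-1}$.

(2) Choose a $P_W$-equivariant map $\operatorname{pr}:G\to\T_W$ such that $f(\operatorname{pr}x)$ is a point of $f(\T_W)$ nearest to $x$. Let $d(x,y)\leq\ell/10$. By quasiconvexity, $f(\operatorname{pr}x)$ and $f(\operatorname{pr}y)$ are within $\ell/10+O(1)$ of each other. By (BG), the path from $\operatorname{pr}x$ to $\operatorname{pr}y$ then contains no whole edge, and its length is at most $\ell/5$.

For $i=0,1$, let $U_i$ be the set of $x$ such that $\operatorname{pr}x$ is at distance more than $\ell/4$ from all lifts of $v_{1-i}$. Any $x,y$ as above lie together in $U_0$ or in $U_1$. The part of $\T_W$ that defines $U_i$ is a union of stars around the lifts of $v_i$. These stars are permuted simply transitively by $P_W$, and they are at least $\ell/2$ apart. So no step of $\nu$ joins points that project to different stars. Hence the restriction of our kernel to $P_W\backslash U_i$ is isomorphic to a restriction of the kernel on $G$. Apply Lemma \ref{cover} with $M=2$.

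(3) Condition \eqref{turn} holds in $\Gamma$, because $G$ is admissible. Suppose that a nontrivial element of $H_{A,g}$ is conjugate into $P_W$. By Lemma \ref{pingpong}(1), there are $c\in T_A$ and a geodesic $\sigma$ following the translate by some $x$ of a line, such that $\sigma$ and $c^{-1}\sigma$ have $4\delta_1$-close subsegments of length $\ell/20-O(1)$. By $(*)$, $x^{-1}cx\in P_W$. This is impossible, since $P_W$ is torsion-free. So $H_{A,g}$ acts freely on $G/P_W$, and Lemma \ref{pingpong}(2) applies.
\end{proof}

The next notion is the hypothesis that we carry through the construction.

\begin{definition}
A pair $(A,F)$ of finite subsets of an admissible group $G$, with $A\neq\emptyset$, is \emph{controlled} if $T_A$ consists of elements of finite order and
\[\|\lambda_G(\nu_{A,g})\|<5|A|^{-1/2}\quad\text{for all }g\in G\setminus F.\]
A subgroup $P$ \emph{respects} $(A,F)$ if the same inequalities hold for $\lambda_{G/P}$.
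\end{definition}

By Lemma \ref{pingpong}, if $T_A$ consists of elements of finite order, then $(A,F)$ is controlled for some $F$. Amenable subgroups respect every controlled pair.

\begin{corollary}\label{respect}
Let $(A,F)$ be controlled. For large $\ell$, the group $P_W$ respects $(A,F)$ for every sparse set $W$ with $|W|\geq2$.
\end{corollary}
\begin{proof}
Let $R$ be given by Lemma \ref{pingpong} for $\Gamma$, and write $\nu=\nu_{A,g}$. If $|g|\geq\ell/20$, use Lemma \ref{sparse}(3). If $R\leq|g|<\ell/20$, then $\nu$ is supported in $B_{\ell/10}$, and Lemma \ref{sparse}(2) gives the bound $4|A|^{-1/2}$. Only finitely many $g\notin F$ have $|g|<R$. For these, apply Lemma \ref{sparse}(2) to $(\check\nu*\nu)^{*k}$. It gives $\|\lambda_{G/P_W}(\nu)\|\leq2^{1/2k}\|\lambda_G(\nu)\|$ for large $\ell$, which suffices if $k$ is large.
\end{proof}

\subsection{A greedy selection}

Call two sparse sets \emph{independent} if no line of one has the same endpoints as a translate of a line of the other. By Lemma \ref{sparse}(1), pairwise independent sparse sets give a malnormal collection of subgroups.

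\begin{lemma}\label{greedy}
Let $\ell$ be large and $n\leq q^{\ell/1000}$. Let $W_1,\dots,W_k$, $k\geq0$, be disjoint sparse sets with at most $n$ elements each. Let $W$ be a possibly empty sparse set with $|W|<n$, independent of all the $W_j$. Then, for all but at most $q^{0.999\ell}$ elements $w\in B_\ell\setminus W$, the set $W\cup\{w\}$ is sparse and independent of all the $W_j$.
\end{lemma}

\begin{proof}
We count the elements $w$ that must be excluded, using \eqref{growth}. There are $O(1)q^{0.9\ell}$ elements in $B_{0.9\ell}$. Three other cases remain.

(i) \emph{A subsegment of $\gamma_w$ of length $\ell/100$ is close to a translate of a subsegment of $\gamma_{w'}$, for some $w'\in W$.} Then $w=w_1sw_2$, where $s$ has $n\ell^{O(1)}$ possible values and $|w_1|+|w_2|\leq0.99\ell+O(1)$. This excludes $n\ell^{O(1)}q^{0.99\ell}$ elements.

(ii) \emph{Some $h\neq1$ maps a subsegment $\gamma_w(I)$ of length $\ell/100$ close to a subsegment of $\gamma_w$.} Put $t=\ell/500$. We claim that $\gamma_w$ has two non-overlapping subsegments of length $t$, one of which is $O(1)$-close to a translate of the other. The element read on one of them determines the element read on the other up to $O(1)$ choices. So the claim excludes only $\ell^{O(1)}q^{0.998\ell}$ elements.

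Up to an error $O(1)$, the element $h$ acts on the parameter in $I$ as a reflection or as a shift by some $s$. For a reflection, take a subinterval on one side of the center. For a shift with $|s|\geq t$, take any subinterval of length $t$. Now let $|s|<t$. If $|s|$ exceeds a large constant, then (BG) shows that $h$ has infinite order and that a part of $\gamma_w(I)$ of length $4t$ lies within $O(1)$ of its axis. The same holds for bounded $|s|$ when $\ell$ is large. Indeed, $h$ then lies in one of finitely many conjugacy classes. The points that it moves by $O(1)$ form a set of diameter $O(1)$ if $h$ has finite order, and lie within $O(1)$ of its axis otherwise. In both cases some power of $h$ translates the axis by an amount between $t$ and $2t+O(1)$. This proves the claim.

(iii) \emph{$W\cup\{w\}$ is sparse but not independent of some $W_j$.} Then a geodesic $\sigma$ follows both a line of $W\cup\{w\}$ and a translate of a line of $W_j$. The first line must use $w$. After a translation it contains the adjacent edges $\gamma_{w'}$ and $\gamma_w$, for some $w'\in W$. There are at most $n$ choices of $w'$.

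The geodesic $\sigma$ runs along $\gamma_{w'}$ and along $\gamma_w$ for parameters in $[0.02\ell,0.8\ell]$. The part along $\gamma_{w'}$ contains at most one break point of the second line. So a subsegment of $\gamma_{w'}$ of length $0.3\ell$ is close to a subsegment of an edge $h\gamma_u$ of the second line, with $u\in W_j$. The two remaining parts of that edge have total length at most $0.7\ell+O(1)$. Hence there are $\ell^{O(1)}q^{0.7\ell}$ choices of $(h,u)$.

Since the sets $W_j$ are disjoint, $(h,u)$ determines $j$ and the tree $hf(\T_{W_j})$ containing the second line. The point $\gamma_w(0.8\ell)$ is close to an edge of this tree at most three steps from $h\gamma_u$. There are $O(n^3)$ such edges, and $w$ is within $0.2\ell$ of that point. This excludes $n^4\ell^{O(1)}q^{0.9\ell}$ elements.

For large $\ell$ the total is less than $q^{0.999\ell}$.
\end{proof}

Adding one unused element at a time, and starting a new set whenever the current one has $n$ elements, we obtain the covering that we need.

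\begin{corollary}\label{ballcover}
Let $\ell$ be large and $2\leq n\leq q^{\ell/1000}$. There are disjoint sparse sets $W_1,\dots,W_k$, each with $n$ elements, such that $\{P_{W_j}\}$ is malnormal and
\[\Big|B_\ell\setminus\bigcup_jW_j\Big|\leq2q^{0.999\ell}.\]
\end{corollary}

\section{Stability under Dehn filling}\label{sec:stable}

In this section $G$ is admissible, and $\{P_i\}$ is a nonempty finite malnormal collection of nontrivial torsion-free quasiconvex subgroups. We use $X$, $\bar X$ and $\delta$ from Theorem \ref{dehn}. The first lemma is a localization of the operator norm, in the spirit of Ozawa's work on relatively hyperbolic groups \cite{Oz06}. For random quotients, the stability of the spectral radius was studied by Ollivier \cite{Ol05}.

\begin{lemma}\label{localize}
Let $\nu$ be a finitely supported probability measure on $G$, and let $\theta>\max_i\|\lambda_{G/P_i}(\nu)\|$. Then $\|\lambda_{\bar G}(\bar\nu)\|<\theta$ for all long fillings.
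\end{lemma}

\begin{proof}
Put $\mu=\check\nu*\nu$, and let $r_0$ bound $d_X(1,s)$ on the support of $\mu$. Fix $k$ and put $r=r_0k$. The kernel $\kappa(x,y)=\bar\mu^{*k}(x^{-1}y)$ on $\bar G$ vanishes unless $d_{\bar X}(x,y)\leq r$.

For $x\in\bar G$, choose a geodesic from $x$ to $1$ in $\bar X$. Let $\sigma_x$ be its initial part of length $r$, or all of it if it is shorter. The \emph{markers} of $x$ are the elements of $\bar G$ within $\delta+1$ of $\sigma_x$, and the horoballs that $\sigma_x$ meets at positive depth. Balls in $\bar X$ are images of balls in $X$. So $x$ has at most $C(r+1)$ markers, with $C$ independent of $k$ and of the filling.

Let $d_{\bar X}(x,y)\leq r$. By thinness of triangles, some points of $\sigma_x$ and $\sigma_y$ are within $\delta$ of each other. A geodesic between these points either meets the Cayley graph or stays at positive depth in one horoball. In both cases $x$ and $y$ have a common marker. So Lemma \ref{cover} applies to the sets $U$ of points having a given marker.

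Put $E=\{e\in G:d_X(1,e)\leq r+\delta+1\}$. Each $U$ lies in a left translate of some $\bar P_i\bar E$. Let $u,u'\in P_i$ and $e,e'\in E$, let $s$ lie in the support of $\mu^{*k}$, and suppose that $\overline{ues}=\overline{u'e'}$. Then $ese'^{-1}$ has its image in $\bar P_i$. For long fillings, Theorem \ref{dehn}(3) gives $ese'^{-1}\in P_i$, and then Theorem \ref{dehn}(1) gives $N_iues=N_iu'e'$. The case $s=1$ is included. So the restriction of $\kappa$ to $\bar P_i\bar E$ is isomorphic to a restriction of $\lambda_{G/N_i}(\mu^{*k})$. By Lemma \ref{cover} and \eqref{herz},
\[\|\lambda_{\bar G}(\bar\nu)\|^{2k}\leq C(r_0k+1)\max_i\|\lambda_{G/P_i}(\nu)\|^{2k}\]
for all long fillings. It remains to choose $k$ large at the outset.
\end{proof}

\begin{lemma}\label{torsion}
Let $c\in G\setminus\{1\}$ have finite order. There is $K$ such that $d_{\bar X}(1,\bar c)\leq K$ and $(y|\bar cy)_1\leq K$ for all $y\in\bar X$ and all long fillings.
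\end{lemma}
\begin{proof}
Put $r=d_X(1,c)+3\delta$, and let $z\in X$ satisfy $d(z,cz)\leq r$. If $z$ had depth greater than $r$, then $c$ would preserve a horoball. This is impossible, because the $P_i$ are torsion-free. So $z$ is within $r+1$ of some $x\in G$ with $d_X(1,x^{-1}cx)\leq3r+2$. There are finitely many such $x$, since $c$ has finite centralizer. Hence \eqref{local} holds in $X$ for some $K\geq d_X(1,c)$. By Theorem \ref{dehn}(2) it holds in $\bar X$ for all long fillings.
\end{proof}

\begin{proposition}\label{stable}
Suppose that every $P_i$ respects each of finitely many controlled pairs $(A,F)$. Consider fillings in which each $P_i/N_i$ is either torsion-free hyperbolic or cyclic of odd order. For all long fillings of this kind, $\bar G$ is admissible and the pairs $(\bar A,\bar F)$ are controlled.
\end{proposition}

\begin{proof}
We may assume that each $A$ injects into $\bar G$, and that a fixed nontrivial commutator survives. So $\bar G$ is hyperbolic and non-abelian.

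Let $C\neq1$ be a finite subgroup of $\bar G$. There is a constant $r$, depending only on $\delta$, with the following property. Some point $z\in\bar X$ has a $C$-orbit of diameter at most $r$; moreover, $z$ can be chosen so that the same holds for every point of a geodesic from $z$ to $xz$, whenever $x$ centralizes $C$. This is the standard existence of quasi-centers, together with the quasi-convexity of displacement.

Suppose first that some point of depth at most $r$ has a $C$-orbit of diameter at most $r$. After a conjugation, $C$ lies in the ball of radius $3r+2$ about $1$. By Theorem \ref{dehn}(2), $C$ lifts isomorphically to a subgroup of $G$ in the corresponding ball. So $C$ is cyclic of odd order. Lemma \ref{torsion} applies to the finitely many nontrivial elements of finite order in that ball. If $x$ commutes with $c\in C\setminus\{1\}$, then $d(x,cx)=d(1,c)$, and hence $d(1,x)\leq(x|cx)_1+d(1,c)\leq2K$. So the centralizer of $c$ is finite.

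Otherwise $z$ has depth greater than $r$, and $C$ preserves the horoball containing $z$. The stabilizer of this horoball is conjugate to some $\bar P_i$ and has torsion, so it is cyclic of odd order. If $x$ centralizes $C$, the geodesic from $z$ to $xz$ cannot reach the Cayley graph. So $x$ preserves the same horoball, and the centralizer of $C$ is finite. Applying these two cases to all finite subgroups, including the cyclic ones, we see that $\bar G$ is admissible.

Now fix one of the pairs $(A,F)$. By Lemmas \ref{torsion} and \ref{pingpong}, there is $R$, \emph{independent of the filling}, such that
\[\|\lambda_{\bar G}(\nu_{\bar A,\bar g})\|\leq2|A|^{-1/2}\quad\text{whenever }d_{\bar X}(1,\bar g)\geq R.\]
Every other $\bar g\notin\bar F$ is the image of an element of the finite set $\{g\in G\setminus F:d_X(1,g)<R\}$. Since the $P_i$ respect $(A,F)$, Lemma \ref{localize} applies to each of these elements with $\theta=5|A|^{-1/2}$.
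\end{proof}

\section{The Howe--Moore property}\label{sec:proof}

\subsection{Three kinds of relations}

\begin{proposition}\label{moves}
Let $G$ be admissible. Fix finitely many controlled pairs and a finite set $E\subseteq G$. Each of the following can be achieved in an admissible quotient $\bar G$ into which $E$ injects and in which the pairs remain controlled.
\begin{enumerate}
\item[(a)] A given element has finite order.
\item[(b)] Two given non-commuting elements generate $\bar G$.
\item[(c)] Let $(A,F)$ be one of the pairs and $g\notin F$. There are finitely many non-abelian subgroups $Q_j\leq\bar G$ such that $\|\pi(\nu_{\bar A,\bar g})\|\leq10|A|^{-\eta}$ for every unitary representation $\pi$ of $\bar G$ for which no $Q_j$ fixes a nonzero vector of $\pi\otimes\bar\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we choose a malnormal collection that respects the pairs, and apply Proposition \ref{stable} to a long filling.

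(a) If the element has infinite order, it lies in a malnormal quasiconvex subgroup $P\cong\z$, which is amenable. Fill by a subgroup of $P$ of large odd index.

(b) Let $H$ be the subgroup generated by the two elements. Choose $m$ with $2m-1>(3m)^{0.999}$, and let $y_1,\dots,y_m\in H$ be free. Use them to define $\Gamma$ as in Section \ref{sec:cover}. For large $\ell$, the set $H\cap B_\ell$ and each of the sets $sH\cap B_\ell$, $s\in S$, have at least $(2m-1)^{\ell-L}$ elements. By Lemma \ref{greedy} with $k=0$, there is a sparse set
\[W=\{w_0,w_1,w_2\}\cup\{sw_s:s\in S\},\qquad w_0,w_1,w_2,w_s\in H,\]
whose listed elements are distinct. By Corollary \ref{respect}, $P_W$ respects the pairs.

The group $P_W$ is free on $z_1=w_1w_0^{-1}$, $z_2=w_2w_0^{-1}$ and the elements $z_s=sw_sw_0^{-1}$. It has retractions onto $\langle z_1,z_2\rangle$ which are injective on any given finite set. Fill by the kernel of such a retraction. Then $\bar z_s\in\bar H$, and hence $\bar s\in\bar H$, for all $s\in S$.

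(c) Put $m=|A|$ and $\nu=\nu_{A,g}$. Define $\Gamma$ using the $m$ elements $aga^{-1}$, so that $q=3m$. Let $\ell$ be large and even. Choose a prime $p\equiv1\pmod4$ such that $D=p+1$ lies between $\frac14q^{\ell/33000}$ and $q^{\ell/33000}$, and put $n=D^{33}$. Take $W_1,\dots,W_k$ from Corollary \ref{ballcover}. By Corollary \ref{respect}, the groups $P_{W_j}$ respect the pairs.

Identify the elements of $W_j$ with the generators of $\FF_n$. This identifies $P_{W_j}$ with the group $P$ of Proposition \ref{gadget}. Fill each $P_{W_j}$ by a subgroup given by that proposition, and let $Q_j$ be its image. For long fillings $Q_j$ is non-abelian. If $k=0$, no filling is needed.

Let $\pi$ be as in the statement, let $\xi$ be a unit vector, and put $\varphi(w)=\langle\pi(\bar w)\xi,\xi\rangle$ for $w\in G$. Proposition \ref{gadget}, applied to $\pi\otimes\bar\pi$, gives
\[\sum_{w\in W_j}|\varphi(w)|^2\leq\frac{5}{\sqrt D}\,|W_j|.\]
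Summing over $j$ and adding the uncovered elements, we get
\[\sum_{w\in B_\ell}|\varphi(w)|^2\leq\frac5{\sqrt D}|B_\ell|+2q^{0.999\ell}\leq O(1)\,q^{(1-1/66000)\ell}.\]
The measure $\mu=(\check\nu*\nu)^{*\ell/2}$ on $G$ is supported in $B_\ell$, and $\|\mu\|_{\ell^2(G)}\leq\|\lambda_G(\nu)\|^\ell\leq(5m^{-1/2})^\ell$. Apply the Cauchy--Schwarz inequality to $\sum_w\mu(w)\varphi(w)$ and take the supremum over $\xi$. This gives
\[\|\pi(\bar\nu)\|\leq O(1)^{1/\ell}\cdot5m^{-1/2}(3m)^{1/2-1/132000}.\]
Since $5\sqrt3<10$, the right hand side is at most $10m^{-\eta}$ for large $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The group $G_0$ is admissible. We construct admissible quotients $G_0\to G_1\to\cdots$. Each $G_k$ comes with finitely many controlled pairs, and with a finite set $E_k$ that injects into $G_{k+1}$. We require that $E_k$ contains the image of $E_{k-1}$, the ball of radius $k$ for a fixed generating set, and the sets $A$ of the current pairs. The pairs are carried along by the quotient maps.

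Consider the following countably many tasks, in which elements of $G_0$ stand for their images in the current group.
\begin{enumerate}
\item[(T1)] For $h\in G_0$: make $h$ of finite order, by (a).
\item[(T2)] For $u,v\in G_0$: if they do not commute, make them generate, by (b).
\item[(T3)] For a nonempty finite $A\subseteq G_0$: make all elements of $T_A$ of finite order, by (a). Then, if $A$ injects into the current group, add a controlled pair $(A,F)$.
\item[(T4)] For such an $A$ and $g\in G_0$: if a pair $(A,F)$ was added and $g\notin F$, apply (c). Put two non-commuting elements of each $Q_j$, their commutator and $1$ into the next set $E_k$.
\end{enumerate}
Enumerate the tasks so that each task (T4) comes after the task (T3) for the same $A$, and carry them out in this order. Let $G$ be the direct limit. Every $E_k$ injects into $G$, so $G$ is infinite. By (T1) and (T2), $G$ is a torsion group whose proper subgroups are all abelian. In particular, every group $Q_j$ that occurs in (T4) maps onto $G$.

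A subgroup of finite index in $G$ is a finitely generated infinite torsion group, so it is not abelian and equals $G$. Finitely generated linear groups are residually finite. Hence all finite-dimensional unitary representations of $G$ are trivial. It follows that, if $\pi$ has no nonzero invariant vector, then neither has $\pi\otimes\bar\pi$.

(1) Lift $A\subseteq G$ bijectively to $G_0$. A pair $(A,F)$ was added in (T3); let $F_A$ be the image of $F$ in $G$. If $g\notin F_A$, then (T4) was applied to a lift of $g$, and (c) gives \eqref{powers}.

(2) Let $\pi$ have no nonzero invariant vector. We may assume that its Hilbert space is separable. It suffices to show that $V=0$ whenever $\pi(g_i)\to V$ in the weak operator topology along a sequence of distinct elements $g_i$.

Apply \eqref{powers} to $g=g_i^{-1}g_j$. Let $j\to\infty$ and then $i\to\infty$. Closed balls of operators are weakly closed, so
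\[\Big\|\frac1{|A|}\sum_{a\in A}\pi(a)V^*V\pi(a)^*\Big\|\leq10|A|^{-\eta}\]
for every nonempty finite $A$. Take $A=\{g_1,\dots,g_m\}$. For each unit vector $\xi$ we get
\[\frac1m\sum_{i=1}^m\|V\pi(g_i)^*\xi\|^2\leq10m^{-\eta}.\]
On the other hand $V\pi(g_i)^*\xi\to VV^*\xi$ weakly, so $\liminf_i\|V\pi(g_i)^*\xi\|\geq\|VV^*\xi\|$. Letting $m\to\infty$ gives $VV^*\xi=0$. Hence $V=0$.

For an arbitrary representation, split off the invariant vectors. This shows that every function in $B(G)$ is a constant plus a function vanishing at infinity.

(3) If an infinite set $E$ satisfied \eqref{sidonG}, the Hahn--Banach theorem would give a function in $B(G)$ taking each of the values $1$ and $-1$ infinitely often on $E$. This contradicts (2). \qed

\section{Some remarks about mixing, characters and unions of Sidon sets}\label{sec:remarks}

\subsection{Further properties of the group}

\begin{corollary}
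The group $G$ constructed above has the following properties.
\begin{enumerate}
\item Every ergodic probability measure preserving action of $G$ is mixing.
\item $G$ has property (T), it is simple, and all its proper subgroups are finite.
\item Every normalized conjugation-invariant positive definite function on $G$ is a convex combination of the constant $1$ and $\delta_1$, the indicator of the identity.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Apply Theorem \ref{main}(2) to the functions of mean zero in $L^2$.

(2) Property (T) follows from \eqref{powers} with $10|A|^{-\eta}<1$. Let $H$ be an infinite subgroup. The coefficient $1_H$ of $\lambda_{G/H}$ does not vanish at infinity, so $\lambda_{G/H}$ has a nonzero invariant vector. Thus $H$ has finite index, and $H=G$. A nontrivial central element of $G$ would lift to a central element of finite order in some $G_k$, which admissibility forbids. So every nontrivial element has a finite centralizer and an infinite conjugacy class. This gives simplicity.

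(3) Such a function is a nonnegative constant plus a positive definite class function vanishing at infinity. The latter is supported at the identity.
\end{proof}

The group $G$ is not finitely presented, since it is an infinite torsion group and a limit of hyperbolic groups. Our method does not decide whether a finitely presented infinite group can have the Howe--Moore property.

\subsection{Unions of Sidon sets}

Besides their existence, the other basic fact about Sidon sets in abelian groups is Drury's theorem \cite{Dr70} that the union of two of them is Sidon. This also fails for discrete groups, even for locally finite ones. The example is elementary and may be known to experts.

Let $H_n$ be the alternating group on $n\geq5$ letters, and fix $t_n\in H_n\setminus\{1\}$. The least dimension $d_n$ of a nontrivial irreducible representation of $H_n$ tends to infinity. Let $(e_h)_{h\in H_n}$ be the standard basis of $(\z/2)^{H_n}$. In the group $\bigoplus_n\big((\z/2)^{H_n}\times H_n\big)$ consider
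\[E=\bigcup_n\{(e_h,h):h\in H_n\},\qquad E'=\bigcup_n\{(e_h,ht_n):h\in H_n\}.\]
Every choice of signs on $E$, or on $E'$, extends to a homomorphism to $\{\pm1\}$. So both sets are Sidon. Now consider the element
\[f_n=\sum_{h\in H_n}\big((e_h,h)-(e_h,ht_n)\big)\]
of the group algebra of $(\z/2)^{H_n}\times H_n$. It vanishes in the irreducible representations that are trivial on $H_n$. In the others it has norm at most $2|H_n|/\sqrt{d_n}$, by the Plancherel formula on $H_n$. The moduli of its coefficients sum to $2|H_n|$. Hence $E\cup E'$ is not a Sidon set.

\begin{thebibliography}{CCLTV}

\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[AGM09]{AGM09} I. Agol, D. Groves and J. F. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).

\bibitem[AO76]{AO76} C. A. Akemann and P. A. Ostrand, \emph{Computing norms in group $C^*$-algebras}, Amer. J. Math. 98 (1976).

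\bibitem[Bo12]{Bo12} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem[CCLTV]{CCLTV} R. Cluckers, Y. de Cornulier, N. Louvet, R. Tessera and A. Valette, \emph{The Howe--Moore property for real and $p$-adic groups}, Math. Scand. 109 (2011).

\bibitem[DS76]{DS76} L. De Michele and P. M. Soardi, \emph{Existence of Sidon sets in discrete FC-groups}, Proc. Amer. Math. Soc. 55 (1976).

\bibitem[Dr70]{Dr70} S. W. Drury, \emph{Sur les ensembles de Sidon}, C. R. Acad. Sci. Paris 271 (1970).

\bibitem[Gr03]{Gr03} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

\bibitem[GM08]{GM08} D. Groves and J. F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

\bibitem[HM79]{HM79} R. E. Howe and C. C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

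\bibitem[LPS88]{LPS88} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988).

\bibitem[Oll05]{Ol05} Y. Ollivier, \emph{Cogrowth and spectral gap of generic groups}, Ann. Inst. Fourier 55 (2005).

\bibitem[Oll06]{Ol06} Y. Ollivier, \emph{On a small cancellation theorem of Gromov}, Bull. Belg. Math. Soc. Simon Stevin 13 (2006).

\bibitem[Ols93]{Ol93} A. Yu. Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).

\bibitem[Os06]{Os06} D. V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem[Os07]{Os07} D. V. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem[OS06]{OS06} D. Osin and D. Sonkin, \emph{Uniformly Kazhdan groups}, preprint (2006).

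\bibitem[Oz06]{Oz06} N. Ozawa, \emph{Boundary amenability of relatively hyperbolic groups}, Topology Appl. 153 (2006).

\bibitem[Pi73]{Pi73} M. A. Picardello, \emph{Lacunary sets in discrete noncommutative groups}, Boll. Un. Mat. Ital. (4) 8 (1973).

\bibitem[Po75]{Po75} R. T. Powers, \emph{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. 42 (1975).

\bibitem[Sc84]{Sc84} K. Schmidt, \emph{Asymptotic properties of unitary representations and mixing}, Proc. London Math. Soc. (3) 48 (1984).

\bibitem[Si03]{Si03} L. Silberman, \emph{Addendum to ``Random walk in random groups'' by M. Gromov}, Geom. Funct. Anal. 13 (2003).

\bibitem[Wa17]{Wa17} S. Wang, \emph{Lacunary Fourier series for compact quantum groups}, Comm. Math. Phys. 349 (2017).

\bibitem[Yo18]{Yo18} S.-G. Youn, \emph{Hardy--Littlewood inequalities on compact quantum groups of Kac type}, Anal. PDE 11 (2018); arXiv:1701.08922.

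\end{thebibliography}

\end{document}
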